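\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Anomalous dissipation and Kolmogorov scaling for SDEs with typical Euler-type nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider forced and damped SDEs whose quadratic nonlinearity lies in the Euler-type constraint class of Bedrossian, Blumenthal, Callis and Liss. The modes are grouped into shells, and the coefficients of all local triads are drawn once and for all from a Gaussian law with the scaling of the Euler equations, as in the random coupling models of Kraichnan and Betchov. We prove that, with high probability, the stationary measure obeys the zeroth law of turbulence: at unit dissipation rate its energy is bounded independently of the viscosity, the length of the inertial range and the dimension. Down to the Kolmogorov scale, the energy flux is asymptotically constant and the third moment of the shell with wave number $k$ is comparable to $k^{-1}$. The energy spectrum obeys the $5/3$ law up to a correction of the exponent that vanishes as the shell ratio grows. We assume that wave numbers and mode counts grow by large fixed factors from shell to shell, and that the number of modes exceeds a power of the Reynolds number. The proof combines a virial inequality with an entropy argument that controls how the stationary measure depends on the random coefficients.
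\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A turbulent fluid that is stirred with fixed power is expected to keep a bounded energy as the viscosity tends to zero. This is the \emph{zeroth law} of turbulence, or \emph{anomalous dissipation}. It requires the nonlinearity to carry a fixed flux of energy across an arbitrarily long range of scales on which damping is negligible. Kolmogorov's theory predicts that in this range the velocity at wave number $k$ has size $k^{-1/3}$; see \cite{Frisch}.

Bedrossian, Blumenthal, Callis and Liss \cite{BBCL} approached this problem through the equations
\begin{equation}\label{eq:SDE}
\dee x=B(x,x)\,\dee t-Ax\,\dee t+\sigma\,\dee W,\qquad x\in\R^d .
\end{equation}
Here $B$ conserves energy and volume and vanishes on the coordinate axes, as a Galerkin truncation of the Euler equations does. They showed that for generic $B$ a stationary measure exists even if fewer than $2d/3$ of the modes are left undamped. Thus a generic nonlinearity transfers \emph{some} energy. The question that motivated their work is whether it transfers enough to keep the energy bounded \emph{uniformly in the length of the inertial range}.

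This paper gives a positive answer for typical local nonlinearities in the same class, when the shells are widely spaced and contain many modes. It also identifies the distribution of energy across scales. The nonlinearity does not depend on time, the noise is additive, and no closure assumption is made.

\subsection{Results for typical nonlinearities}

Write $B_b(x,x')^i=\sum_{j,l}b^i_{jl}x^jx'^l$ with $b^i_{jl}=b^i_{lj}$. By \cite[Section 3.1]{BBCL}, the constraint class $\Bc$ consists of the tensors $b$ that vanish whenever two indices coincide and satisfy
\begin{equation}\label{eq:jacobi}
b^i_{jl}+b^j_{il}+b^l_{ij}=0 .
\end{equation}
Fix $\lambda>1$ and integers $M,m\ge2$ and $N\ge1$. Divide the coordinates into shells,
\[
\R^d=V_0\oplus\dots\oplus V_N,\qquad \dim V_n=m_n=mM^n ,
\]
and give $V_n$ the wave number $k_n=\lambda^n$. The choice $M=\lambda^3$ is the mode count of a three-dimensional fluid. We write $x_n$ for the component of $x$ in $V_n$, and $n(i)$ for the shell of the index $i$. A set $\{i,j,l\}$ of three distinct indices is a \emph{local triad} if their shells differ by at most one. Its \emph{level} is the highest of these shells.

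\begin{definition}[Gaussian ensemble]\label{def:ensemble}
Independently for each local triad, of level $n$ say, let $(b^i_{jl},b^j_{il},b^l_{ij})$ be a centered isotropic Gaussian vector in the plane \eqref{eq:jacobi} whose coordinates have variance $k_n^2/(2m_n)$. Set all other coefficients to zero.
\end{definition}

This is a nondegenerate Gaussian measure on the space of all local nonlinearities in $\Bc$. It is normalized so that the triads of level $n$ form a bilinear map of norm comparable to $k_n$, whatever the number of modes.

In \eqref{eq:SDE} we take $B=B_b$, a standard Brownian motion $W$ in $\R^d$, and
\[
A=\gamma_n\,\mathrm{Id},\qquad \sigma=(2\epsilon_n/m_n)^{1/2}\,\mathrm{Id}\qquad\text{on }V_n ,
\]
where $\gamma_n,\epsilon_n>0$. The power injected into shell $n$ is $\epsilon_n$. By rescaling $x$ and $t$ we assume $\sum_n\epsilon_n=1$. For each $b$ there is a unique stationary measure $\mu_b$, and all its moments are finite. We write $\av{\cdot}$ for integration against $\mu_b$. It\^o's formula gives
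\begin{equation}\label{eq:balance}
\sum_n\gamma_n\av{|x_n|^2}=1,\qquad
\av{\Pi_n}=\sum_{j\le n}\big(\epsilon_j-\gamma_j\av{|x_j|^2}\big),
\end{equation}
where $\Pi_n=\sum_{j>n}x_j\cdot B(x,x)_j$ is the energy flux past shell $n$.

The damping may be as weak as we like in the inertial range. We only ask that it does not change abruptly once it is significant, and that it is strong at the truncation.

\begin{assumption}\label{as:damping}
For some $\Lambda\ge1$ we have $k_N\le\Lambda\gamma_N$, and $\gamma_n\le\Lambda(\gamma_{n'}+k_{n'}^{2/3})$ whenever $|n-n'|=1$.
\end{assumption}

The role of the Reynolds number is played by
\[
\Theta=k_N+M^N+\max_n\big(\gamma_n+\gamma_n^{-1}+\epsilon_n^{-1}\big).
\]
Throughout, $C$ and $c$ denote positive absolute constants.

\begin{theorem}\label{thm:main}
There are absolute constants $\lambda_0,M_0,p$ with the following property. Let $\lambda\ge\lambda_0$, $M\ge M_0$ and $m\ge\Theta^p$, and let Assumption~\ref{as:damping} hold. Then, with probability at least $1-m^{-1/p}$ over $b$, the measure $\mu_b$ has the following properties.
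\begin{itemize}
\item[(i)] \emph{(Zeroth law)} The mean dissipation rate is $1$, and $\av{|x|^2}\le C\Lambda$.
\item[(ii)] \emph{(Constant flux)} For every $n<N$,
\[
|\av{\Pi_n}-1|\le e_n:=\sum_{j>n}\epsilon_j+C\Lambda\sum_{j\le n}\gamma_jk_j^{-2/3}.
\]
\item[(iii)] \emph{(Kolmogorov scaling)} For every $n$ we have $\av{|x_n|^3}\le C\Lambda^{3/2}k_n^{-1}$. If $n<N$ and $e_n\le1/2$, then also $\av{|x_n|^3}\ge c\lambda^{-2}\Lambda^{-3}k_n^{-1}$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:viscous}
The main example is viscosity: $\gamma_n=\nu k_n^2$ with $\nu<1$ and $k_N\ge\nu^{-1}$. Then $\Lambda=\lambda^2$, so no constant in (i)--(iii) depends on $\nu$. By comparison, \eqref{eq:balance} alone gives $\av{|x|^2}\le\nu^{-1}$. Suppose that $\epsilon_n=k_n^{-q}$ for $n\ge1$, with any fixed $q\ge1$. Then
\[
e_n\le 2k_{n+1}^{-1}+C\lambda^2\nu k_n^{4/3},
\]
so the inertial range extends to a constant multiple of the Kolmogorov wave number $\nu^{-3/4}$. For the smallest admissible $N$, the parameter $\Theta$ is at most a constant times a power of $\nu^{-1}$.

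Assumption~\ref{as:damping} still holds with $\Lambda=\lambda^2$ if, for $k_n\le\nu^{-3/4}$, the rates $\gamma_n$ are lowered to arbitrarily small positive numbers.
\end{remark}

\begin{remark}
The theorem concerns a joint limit: as $\nu\to0$, the number $m$ of modes in the first shell has to grow polynomially. We do not prove the zeroth law at fixed $m$, or for a small ratio such as $\lambda=2$. The numbers $\gamma_n$ and $\epsilon_n$ must also be positive, although their smallness affects only the threshold for $m$. Hence Theorem~\ref{thm:main} does not contain the existence theorem of \cite{BBCL}, where some of them vanish.
\end{remark}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}\label{sec:outline}

\subsubsection*{The transfer mechanism}

In the Kolmogorov variables $v_n=k_n^{1/3}x_n$, the goal is to bound every $v_n$ by a constant. For large $\lambda$ the leading triads have two modes $i,j$ in shell $n-1$ and one mode $l$ in shell $n$. For $u,u'\in V_{n-1}$ and $z\in V_n$, define the vector $Q_n(u,u')\in V_n$ and the matrices $S_n(z),K_n(z)$ on $V_{n-1}$ by
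\[
Q_n(u,u')^l=\frac1{k_n}\sum_{i,j}b^l_{ij}u^iu'^j,\quad
S_n(z)_{ij}=\frac1{k_n}\sum_lb^l_{ij}z^l,\quad
K_n(z)_{ij}=\frac1{k_n}\sum_l(b^i_{jl}-b^j_{il})z^l .
\]
Then $u'\cdot S_n(z)u=z\cdot Q_n(u,u')$, and $K_n(z)$ is antisymmetric. Up to a change of time scale, the leading part of the drift of $v_n$ is
\[
Q_n(v_{n-1},v_{n-1})-S_{n+1}(v_{n+1})v_n+K_{n+1}(v_{n+1})v_n .
\]

For large $M$, the map $Q_n$ behaves like the symmetric tensor product $u\odot u'=\frac12(uu'^{\top}+u'u^{\top})$. Ignore $K$ for a moment, and imagine a state of large amplitude that carries no flux. The force $Q_n(v_{n-1},v_{n-1})$ then has length about $|v_{n-1}|^2$ and is orthogonal to $v_n$. The symmetric product of orthogonal unit vectors has norm $2^{-1/2}$. So the next shell can oppose this force with strength at most about $2^{-1/2}|v_n||v_{n+1}|$, which is not enough if $v_{n-1}$ has the largest amplitude. The largest amplitude must therefore be controlled by the flux. Section~\ref{sec:bounds} turns this observation into a virial inequality that is valid for time-dependent states.

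\subsubsection*{Sufficient conditions}

The argument fails in two places. First, $Q_n(u,u)$ vanishes on the coordinate axes. Second, $K_n(z)$ has norm of order $M^{-1/2}|z|$ for most $z$, but of order $|z|$ for some special $z$ that depend on $b$. We measure both defects by
\[
\Delta(x)=\|x\|_\infty+\sum_{n=1}^N\Delta_n(x),\qquad
\Delta_n(x)=\big(\|K_n(x_n)\|-4M^{-1/2}|x_n|\big)_+ .
\]
Here $\|\cdot\|$ is the operator norm. We write $\|\cdot\|_F$ for the Frobenius norm, and $P^{\circ}$ for a matrix $P$ with its diagonal set to zero. Let $B^{(n)}$ be the part of $B$ formed by the triads of level $n$. Consider the following conditions on $b$.

\begin{itemize}
\item[(1)] (Boundedness) $|B^{(n)}(x,x')|\le C_0k_n|x||x'|$ for all $n,x,x'$. The absolute constant $C_0$ is fixed in Section~\ref{sec:nets}.
\item[(2)] (Near isometry) For $1\le n\le N$ and all $u,u'\in V_{n-1}$,
\[
\big|\,|Q_n(u,u')|-\|(u\odot u')^{\circ}\|_F\big|\le\tfrac1{100}|u||u'| .
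\]
\item[(3)] (Exceptional states are rare) $\av{\Delta^3}\le k_N^{-3}$.
\end{itemize}

Theorem~\ref{thm:main} follows from two propositions, proved in Sections~\ref{sec:bounds} and~\ref{sec:typical}.

\begin{proposition}\label{prop:sufficient}
Let $\lambda$ and $M$ exceed suitable absolute constants, and let Assumption~\ref{as:damping} hold. If a local $b\in\Bc$ satisfies (1)--(3), then $\mu_b$ satisfies (i)--(iii).
\end{proposition}

\begin{proposition}\label{prop:typical}
There are absolute constants $M_0,p$ such that, for $M\ge M_0$ and $m\ge\Theta^p$, conditions (1)--(3) hold with probability at least $1-m^{-1/p}$.
\end{proposition}

\begin{remark}
Conditions (1) and (2) are standard estimates for random tensors. Condition (3) is the main difficulty, since $\mu_b$ has had infinite time to adapt to $b$. We write $B(x,x)=Z(x)x$ with $Z$ antisymmetric, and extract a Gaussian array $\xi$ from the matrices $Z(x(t))$ along a stationary trajectory. The pair formed by $\xi$ and a slightly shifted noise has relative entropy $O(m)$ with respect to an independent pair, \emph{however long the trajectory is}. Each visit to an exceptional state costs entropy of order $m$. Such visits therefore take up a vanishing fraction of the time.
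\end{remark}

\subsection{Results on the energy spectrum}

Part (iii) bounds the energy of shell $n$ by a multiple of $k_n^{-2/3}$. This is the upper bound in Kolmogorov's $5/3$ law. A matching lower bound could fail because of intermittency. The second theorem, proved in Section~\ref{sec:spectrum}, limits the size of this effect.

\begin{theorem}\label{thm:spectrum}
In Theorem~\ref{thm:main}, let $\gamma_n=\nu k_n^2$ with $\nu<1$ and $k_N\ge\nu^{-1}$, and let $\epsilon_n\le k_n^{-1}$ for all $n$. There are $0<\delta\le C/\log\lambda$ and $c_\lambda>0$, depending only on $\lambda$, such that on the same event
\[
c_\lambda k_n^{-2/3-\delta}\le\av{|x_n|^2+|x_{n+1}|^2}\le C\lambda^2k_n^{-2/3}
\qquad\text{whenever }\ \nu k_n^{4/3+\delta}\le1 .
\]
\end{theorem}

\subsection{Previous work and discussion}

The existence of stationary measures for \eqref{eq:SDE} with degenerate damping was studied by Bedrossian and Liss \cite{BL} and in \cite{BBCL}. Herzog and Mattingly \cite{HM} treated randomly split models. These works keep the dimension and the damping fixed, and do not give bounds that are uniform in the inertial range.

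Uniform bounds are known for models with special structure. Examples are the linear shell models of Mattingly, Suidan and Vanden-Eijnden \cite{MSV} and the Burgers equation \cite{Boritchev}. The results closest to ours concern the scalar dyadic model. Cheskidov and Friedlander \cite{CF} proved its dissipation anomaly for constant forcing. For white noise forcing, Friedlander, Glatt-Holtz and Vicol \cite{FGV} constructed inviscid stationary states with constant flux and the Kolmogorov upper bound on the spectrum. Those proofs use an invariant cone of positive solutions. The dyadic model does not conserve volume, so it is not in $\Bc$. Our leading triads connect the same shells as in the dyadic model, but their coefficients have random signs. Moreover, in $\Bc$ there can be no uniform dissipation estimate for all trajectories: without noise, a solution that starts on an axis of $V_0$ decays only at the rate $\gamma_0$.

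Random triad coefficients were introduced by Kraichnan \cite{Kraichnan} and Betchov \cite{Betchov}. In the limit of many modes they lead to the direct interaction approximation; see \cite{HR} for a recent account. Related spherical models were studied by Mou and Weichman \cite{MW} and by Eyink \cite{Eyink}. For shell versions, Kolmogorov scaling is expected in this limit, and Pierotti \cite{Pierotti} observed it numerically. Definition~\ref{def:ensemble} is a model of this family. We know of no earlier proof of the zeroth law for the stationary measure of such a model. Our proof does not pass through the closure equations.

Several tools are borrowed. Correlations between neighboring shells serve as Lyapunov functions for the dyadic model in \cite{Cheskidov}. Condition (2) is a restricted isometry property for matrices of low rank, as in \cite{CP}. Revealing Gaussian disorder along a trajectory is Bolthausen's conditioning method \cite{Bolthausen}. Playing a fixed amount of entropy against a long time interval goes back to Guo, Papanicolaou and Varadhan \cite{GPV}. The entropy bound for a shifted Brownian motion is F\"ollmer's, and we use it in the form given by Lehec \cite{Lehec}.

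\section{Uniform bounds on the stationary measure}\label{sec:bounds}

In this section we prove Proposition~\ref{prop:sufficient}. We fix a local $b\in\Bc$ that satisfies (1)--(3), and put $\beta=\lambda^{2/3}\ge2$. Quantities indexed by shells outside $\{0,\dots,N\}$ are zero. We use repeatedly that
\begin{equation}\label{eq:stationarity}
\av{B(x,x)\cdot\nabla\Phi}=\av{Ax\cdot\nabla\Phi}-\tfrac12\av{\operatorname{tr}\sigma^2\nabla^2\Phi}
\end{equation}
for every $C^2$ function $\Phi$ whose first two derivatives grow at most polynomially.

\subsection{Kolmogorov rescaling of the SDE}

Recall that $v_n=k_n^{1/3}x_n$, so that $|x_n|^2=\beta^{-n}|v_n|^2$.

\begin{lemma}
We have $k_n^{1/3}B(x,x)_n=\beta^{n+1}F_n$, where
\begin{equation}\label{eq:F}
\begin{aligned}
F_n={}&Q_n(v_{n-1},v_{n-1})-S_{n+1}(v_{n+1})v_n+K_{n+1}(v_{n+1})v_n\\
&+O\big(\lambda^{-1/3}(|v_{n-1}||v_n|+|v_n|^2+|v_{n+1}|^2)\big).
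\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{eq:flux}
\beta^{-1}\Pi_{n-1}=v_n\cdot Q_n(v_{n-1},v_{n-1})+O\big(\lambda^{-1/3}|v_{n-1}||v_n|^2\big).
\end{equation}
The implied constants and the norms of $Q_n,S_n,K_n$ are bounded by absolute constants.
\end{lemma}

\begin{proof}
By \eqref{eq:jacobi}, $2b^i_{jl}=-b^l_{ij}+(b^i_{jl}-b^j_{il})$. Hence the pairs $(x_{n-1},x_{n-1})$ and $(x_n,x_{n+1})$ contribute
\[
k_nQ_n(x_{n-1},x_{n-1})+k_{n+1}\big(K_{n+1}(x_{n+1})-S_{n+1}(x_{n+1})\big)x_n
\]
to $B(x,x)_n$. By (1), the other pairs contribute $O(k_n|x_{n-1}||x_n|+k_n|x_n|^2+k_{n+1}|x_{n+1}|^2)$. Substituting $x_j=k_j^{-1/3}v_j$ gives \eqref{eq:F}. Triads that lie in the shells $j\ge n$ cancel in $\Pi_{n-1}$. What is left is the product of $x_n$ with those terms of $B(x,x)_n$ that contain $x_{n-1}$, and this gives \eqref{eq:flux}. The bounds on the norms follow from (1).
\end{proof}

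We have $\|(u\odot u)^\circ\|_F\ge|u|^2-\|u\|_\infty|u|$, and $\|u\odot u'\|_F=2^{-1/2}|u||u'|$ if $u\perp u'$. So (2) implies
\begin{gather}
0.99|u|^2-\|u\|_\infty|u|\le|Q_n(u,u)|\le1.01|u|^2,\label{eq:Qdiag}\\
|Q_n(u,u')|\le0.72|u||u'|\qquad\text{if }u\perp u'.\label{eq:Qperp}
\end{gather}

\subsection{A virial inequality}

Fix $1\le n\le N$ and a parameter $\eta\in(0,1)$. We abbreviate
\[
u=v_{n-1},\quad y=v_n,\quad z=v_{n+1},\quad \rho=1+\sum_{j=n-2}^{n+1}|v_j|,
\]
\[
[u]=(1+|u|^2)^{1/2},\qquad f=Q_n(u,u),\qquad h=f/[u].
\]
We also need the rescaled energy of the tail and two related quantities,
\[
E=\beta^n\sum_{j\ge n}|x_j|^2,\qquad \tau=E-|y|^2=\sum_{j\ge1}\beta^{-j}|v_{n+j}|^2,\qquad w=E+\eta^2[u]^2 .
\]
The test function is
\[
\Phi=(h\cdot y)\Big(1+\frac{\tau}{2w}\Big).
\]
The second factor cancels the part of the reaction of shell $n+1$ that is parallel to $y$. Regarding $\Phi$ as a function of $(u,y,E)$, we have
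\begin{equation}\label{eq:derivs}
\nabla_y\Phi=\Big(1+\frac\tau{2w}\Big)h-\frac{h\cdot y}{w}\,y,\qquad
\partial_E\Phi=\frac{(h\cdot y)(w-\tau)}{2w^2}.
\end{equation}
Since $|h|\le1.01|u|$, $\|\nabla h\|\le C$ and $w=|y|^2+\tau+\eta^2[u]^2$,
\begin{equation}\label{eq:derivbounds}
|\nabla_y\Phi|\le C|u|,\qquad|\nabla_u\Phi|\le C|y|,\qquad|y||\partial_E\Phi|\le C|u|,\qquad|\partial_E\Phi|\le C/\eta .
\end{equation}

\begin{lemma}\label{lem:virial}
At every $x\in\R^d$,
\begin{align*}
\beta^{-n-1}B(x,x)\cdot\nabla\Phi\ge{}&0.98|u|^3-0.73|u||y||z|-C\big(\eta+\lambda^{-1/3}+M^{-1/2}\big)\rho^3\\
&-C\rho^2\big(1+\eta^{-1}\sqrt\tau+k_N^{1/3}\Delta\big).
\end{align*}
\end{lemma}

\begin{proof}
The derivative of $E$ along $B$ is $2\beta^n\Pi_{n-1}$. So the left side equals
\[
\nabla_y\Phi\cdot F_n+2\beta^{-1}\Pi_{n-1}\partial_E\Phi+\beta^{-1}\nabla_u\Phi\cdot F_{n-1}.
\]
By \eqref{eq:F}, \eqref{eq:flux} and \eqref{eq:derivbounds}, this is $I_1-I_2+I_3+O(\lambda^{-1/3}\rho^3)$, where
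\[
I_1=\nabla_y\Phi\cdot f+2(y\cdot f)\partial_E\Phi,\qquad
I_2=z\cdot Q_{n+1}(y,\nabla_y\Phi),\qquad
I_3=\nabla_y\Phi\cdot K_{n+1}(z)y .
\]

Since $h$ is a positive multiple of $f$, we have $0\le(h\cdot y)(y\cdot f)\le w\,h\cdot f$. By \eqref{eq:derivs},
\[
I_1=\Big(1+\frac\tau{2w}\Big)h\cdot f-\frac{\tau}{w^2}(h\cdot y)(y\cdot f)\ge\Big(1-\frac\tau{2w}\Big)h\cdot f .
\]
Now use \eqref{eq:Qdiag}, together with $\tau/w\le\sqrt{\tau/w}\le\sqrt\tau/(\eta[u])$ and $|u|^4/[u]\ge|u|^3-|u|$. This gives
\[
I_1\ge0.98|u|^3-|u|-2\|u\|_\infty|u|^2-C\eta^{-1}|u|^2\sqrt\tau ,
\]
and $\|u\|_\infty\le k_N^{1/3}\Delta$.

The term $I_2$ vanishes if $y=0$. Otherwise let $h^\perp$ be the component of $h$ orthogonal to $y$, and put $q^2=\tau+\eta^2[u]^2$, so that $w=|y|^2+q^2$. By \eqref{eq:derivs},
\[
\nabla_y\Phi-h^\perp=\frac\tau{2w}h+\frac{q^2}w(h-h^\perp),
\qquad\text{so}\qquad |y|\,|\nabla_y\Phi-h^\perp|\le q|h| .
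\]
Applying \eqref{eq:Qperp} to the pair $(y,h^\perp)$, we obtain
\[
|I_2|\le0.73|u||y||z|+C|u||z|\big(\sqrt\tau+\eta[u]\big).
\]
Finally, $|I_3|\le C|u||y|(4M^{-1/2}|z|+k_N^{1/3}\Delta)$ by the definition of $\Delta$.
\end{proof}

\subsection{Concluding the proof of Proposition~\ref{prop:sufficient}}

Let $X=\max\{1,\max_j\av{|v_j|^3}^{1/3}\}$, which is finite. We will show that $X\le C\sqrt\Lambda$. We first bound the right side of \eqref{eq:stationarity}.

\emph{Damping.} We have
\[
Ax\cdot\nabla\Phi=\gamma_{n-1}u\cdot\nabla_u\Phi+\gamma_ny\cdot\nabla_y\Phi+2\beta^n\partial_E\Phi\sum_{j\ge n}\gamma_j|x_j|^2 .
\]
If $\{j,j'\}=\{n-1,n\}$, then \eqref{eq:balance} and Assumption~\ref{as:damping} give
\[
\gamma_j\av{|x_j||x_{j'}|}\le\big(\gamma_j\av{|x_{j'}|^2}\big)^{1/2}\le\big(\Lambda(1+X^2)\big)^{1/2}.
\]
Since $|u||y|\le\beta^n|x_{n-1}||x_n|$, it follows from \eqref{eq:derivbounds} and \eqref{eq:balance} that
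\[
\beta^{-n-1}\av{|Ax\cdot\nabla\Phi|}\le C\sqrt\Lambda X+C/\eta .
\]

\emph{Noise.} Now regard $\Phi$ as a function of $u$ and $\zeta=\beta^{n/2}(x_j)_{j\ge n}$. The noise that drives $(u,\zeta)$ has a covariance of trace at most $2\beta^n$. The factor $1+\tau/(2w)$ is a ratio of quadratic forms in the vector $(\zeta,\eta u,\eta)$, whose length is $\sqrt w$. Its gradient and Hessian therefore have norms at most $Cw^{-1/2}$ and $Cw^{-1}$. The gradient and Hessian of $h\cdot y$ have norms at most $C(|u|+|y|)$ and $C(1+|y|)$. As $|u|\le\sqrt w/\eta$, the Hessian of $\Phi$ in $(u,\zeta)$ has norm at most $C(|y|+1/\eta)$. Hence
\[
\beta^{-n-1}\av{|\operatorname{tr}\sigma^2\nabla^2\Phi|}\le C(X+1/\eta).
\]

\emph{The shells below $N$.} Minkowski's inequality gives $\av{\rho^3}^{1/3}\le5X$ and $\av{\tau^{3/2}}^{1/3}\le C\lambda^{-1/3}X$. Condition (3) gives $k_N\av{\Delta^3}\le1$. Average Lemma~\ref{lem:virial}, and use \eqref{eq:stationarity} and H\"older's inequality:
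\[
0.98\av{|v_{n-1}|^3}\le\big(0.73+C\eta+C\eta^{-1}\lambda^{-1/3}+CM^{-1/2}\big)X^3+CX^2+C\sqrt\Lambda X+C/\eta .
\]
Fix a small absolute $\eta$, and then take $\lambda$ and $M$ so large that the coefficient of $X^3$ is at most $0.8$. We conclude that
\begin{equation}\label{eq:inner}
\av{|v_j|^3}\le0.9X^3+CX^2+C\sqrt\Lambda X\qquad(0\le j<N).
\end{equation}

\emph{The last shell.} Applying \eqref{eq:stationarity} to $|x|^3$ gives $\av{|x|\,Ax\cdot x}\le2\av{|x|}\le CX$. Therefore
\begin{equation}\label{eq:last}
\av{|v_N|^3}\le\frac{k_N}{\gamma_N}\av{|x|\,Ax\cdot x}\le C\Lambda X .
\end{equation}

Together, \eqref{eq:inner} and \eqref{eq:last} show that $X\le C\sqrt\Lambda$. This is the upper bound in (iii). It implies $\av{|x_j|^2}\le C\Lambda k_j^{-2/3}$, and then (i) and (ii) follow from \eqref{eq:balance}. If $e_n\le1/2$, then (ii), \eqref{eq:flux} and H\"older's inequality give
\[
\tfrac12\le\av{\Pi_n}\le C\beta\av{|v_n|^3}^{1/3}X^2 .
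\]
This is the lower bound in (iii). \qed

\section{Typical nonlinearities}\label{sec:typical}

In this section we prove Proposition~\ref{prop:typical}. Section~\ref{sec:nets} treats conditions (1) and (2). Section~\ref{sec:entropy} proves the entropy bound. Sections~\ref{sec:deloc} and~\ref{sec:K} apply it to the two parts of $\Delta$.

We use the following standard facts.
\begin{itemize}
\item[(G)] If $g$ is a standard Gaussian vector and $\varphi$ is $L$-Lipschitz, then $\log\E e^{t(\varphi(g)-\E\varphi(g))}\le t^2L^2/2$. A standard Gaussian $d_1\times d_2$ matrix has expected norm at most $\sqrt{d_1}+\sqrt{d_2}$. See \cite{BLM,Vershynin}.
\item[(E1)] Relative entropy $H$ obeys the chain rule and does not increase under measurable maps. Moreover $\int\varphi\,\dee P\le H(P|P_0)+\log\int e^\varphi\,\dee P_0$.
\item[(E2)] If $W$ is a Brownian motion for some filtration and $\phi$ is progressively measurable, then the law of $W+\int_0^\cdot\phi\,\dee t$ has entropy at most $\frac12\E\int|\phi|^2\dee t$ relative to Wiener measure \cite[Proposition 1]{Lehec}.
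\end{itemize}

\subsection{Boundedness and near isometry}\label{sec:nets}

The trilinear form $x''\cdot B^{(n)}(x,x')$ lives on $V_{n-1}\oplus V_n$, which has dimension at most $2m_n$. For fixed unit vectors it is a centered Gaussian of variance at most $Ck_n^2/m_n$. Its norm is at most twice its maximum over triples from a $\frac16$-net of the sphere, and there is such a net with at most $13^{2m_n}$ points. So for a suitable absolute $C_0$,
\begin{equation}\label{eq:tensor}
\PP\big(\|B^{(n)}\|>tk_n\big)\le e^{-ct^2m_n}\qquad(t\ge C_0).
\end{equation}

For fixed unit vectors $u,u'\in V_{n-1}$, the $m_n$ coordinates of $Q_n(u,u')$ are independent centered Gaussians of variance $\|(u\odot u')^\circ\|_F^2/m_n$. Thus the inequality in (2), with $\frac1{200}$ in place of $\frac1{100}$, fails with probability at most $2e^{-cm_n}$. When (1) holds, its left side is $C$-Lipschitz on pairs of unit vectors. It then suffices to check it on a net of $C^{m_{n-1}}$ pairs. If $M=m_n/m_{n-1}$ exceeds an absolute constant, the union bound applies. Summing over $n$, we find
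\begin{equation}\label{eq:12}
\PP\big(\text{(1) or (2) fails}\big)\le Ce^{-cm}.
\end{equation}

\subsection{An entropy bound along stationary trajectories}\label{sec:entropy}

From now on $x(t)$ is the stationary solution of \eqref{eq:SDE}, and $\E$ averages over both $b$ and this solution. Let $\gamma_*=\min_n\gamma_n$, and let $T\ge1$ be an integer. We write $\lesssim$ for an inequality up to a factor $\Theta^C$, and $\lesssim_T$ for one up to a factor $(\Theta T)^C$. For example, $m\le d\lesssim m$ and $\|\sigma^{-1}\|^2\lesssim m$.

It\^o's formula bounds $\av{|x|^{2q}}$ by a constant depending on $q$ times $\gamma_*^{-q}$, for every $b$. With \eqref{eq:tensor} and $\operatorname{tr}\sigma^2=2$, this gives, for each fixed $q$,
\begin{equation}\label{eq:moments}
\E|x(t)|^q\lesssim1,\qquad\E\|B\|^q\lesssim1,\qquad\E|x(t)-x(t')|^q\lesssim|t-t'|^{q/2}\quad(|t-t'|\le1).
\end{equation}

\begin{definition}
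A \emph{splitting} is a realization of the Gaussian ensemble in the form $B(x,x)=B'(x,x)+Z(x)x$, where $Z(y)$ is the antisymmetric matrix with entries
\[
Z(y)_{ij}=d^{-1/2}\sum_ls_{ijl}\,g_{ijl}\,y^l\qquad(i<j).
\]
The numbers $0\le s_{ijl}\lesssim1$ are deterministic. The $g_{ijl}$ are independent standard Gaussians, independent of $B'$.
\end{definition}

The net argument above shows that $\sup_{|y|=1}\|Z(y)\|$ has moments $\lesssim1$. Note also that $x\cdot B'(x,x)=0$. We will use two splittings.

\emph{Splitting I.} Take $B'=0$. Take $s_{ijl}^2=dk_n^2/m_n$ on local triads of level $n$, and $s_{ijl}=0$ otherwise. To check the law of $B$, write $Z(y)_{ij}=\sum_l\omega_{ijl}y^l$. Then
\[
2(b^i_{jl},b^j_{il},b^l_{ij})=(\omega_{ijl}-\omega_{lij},\ \omega_{jli}-\omega_{ijl},\ \omega_{lij}-\omega_{jli}).
\]
The three variables $\omega$ are independent with variance $k_n^2/m_n$, so this is Definition~\ref{def:ensemble}.

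\emph{Splitting II.} Fix $n\ge1$, and let $Z(y)$ be $k_nK_n(y_n)$ on $V_{n-1}$ and zero on the other shells. Then $s_{ijl}^2=s^2:=3dk_n^2/(2m_n)$ if $n(i)=n(j)=n-1$ and $n(l)=n$, and $s_{ijl}=0$ otherwise. The remainder $B'$ is independent of $Z$, because $b^i_{jl}-b^j_{il}$ is uncorrelated with $b^l_{ij}$.

\medskip
Fix a splitting. Sample the trajectory at the points $y_r=x(r/T)$ for $0\le r\le T^2$, and put
\[
Z_r=Z(y_r)+(Td)^{-1/2}G_r .
\]
Here the $G_r$ are antisymmetric matrices whose entries above the diagonal are standard Gaussians, independent of each other and of everything else. Define
\[
\widetilde W(t)=W(t)+\int_0^t\sigma^{-1}\big(Z(x(t'))-Z_{\lfloor t'T\rfloor}\big)x(t')\,\dee t' .
\]
Then, on $[0,T]$,
\begin{equation}\label{eq:frozen}
\dee x=\big(B'(x,x)+Z_{\lfloor tT\rfloor}x-Ax\big)\dee t+\sigma\,\dee\widetilde W .
\end{equation}
For each index $l$, let $P_l$ be the matrix $(y_r^ly_{r'}^l)_{r,r'}$. For each pair $e=(i,j)$ with $i<j$, let $Z^e=((Z_r)_{ij})_r\in\R^{T^2+1}$, and set
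\begin{equation}\label{eq:xi}
\Gamma^e=T^{-1}\mathrm{Id}+\sum_ls_{ijl}^2P_l=L^e(L^e)^\top,\qquad \xi^e=\sqrt d\,(L^e)^{-1}Z^e .
\end{equation}
Here $L^e$ is the lower triangular Cholesky factor. Let $\PP_0$ be the law under which the array $\xi=(\xi^e_r)$ is standard Gaussian and $\widetilde W$ is an independent Brownian motion on $[0,T]$.

\begin{lemma}\label{lem:entropy}
The law of $(\xi,\widetilde W)$ has entropy $\lesssim m$ relative to $\PP_0$, uniformly in $T$.
\end{lemma}

\begin{proof}
Equation \eqref{eq:frozen} can be solved pathwise on one interval of length $1/T$ after another. The solution is unique and global, since the noise is additive and $B'$ conserves energy. So $(\xi,\widetilde W)$ is a measurable function of $(g,G,B',x(0),\widetilde W)$. We compare the law of these data with a reference law, under which $(g,G,B')$ is unchanged, $x(0)$ is an independent $\mathcal N(0,\sigma^2)$ vector, and $\widetilde W$ is an independent Brownian motion.

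\emph{Under the reference law, $(\xi,\widetilde W)$ has law $\PP_0$.} Condition on $(B',x(0),\widetilde W)$. The vectors $\bar g_e=((g_{ijl})_l,((G_r)_{ij})_r)$ are independent standard Gaussians. We have $\sqrt d\,Z^e_r=\bar g_e\cdot q_{e,r}$, where
\[
q_{e,r}=\big((s_{ijl}y_r^l)_l,\ T^{-1/2}\mathbf e_r\big)
\]
and $\mathbf e_r$ is the $r$th basis vector of $\R^{T^2+1}$. The Gram matrix of $(q_{e,r})_r$ is $\Gamma^e$. Hence $\xi^e_r=\bar g_e\cdot o_{e,r}$, where $(o_{e,r})_r$ is the Gram--Schmidt orthonormalization of $(q_{e,r})_r$.

By \eqref{eq:frozen}, the point $y_r$ and hence all the vectors $o_{e,r}$ are determined by the entries of $\xi$ with time index less than $r$. By induction on $r$, conditionally on these entries, the components of the $\bar g_e$ orthogonal to $o_{e,0},\dots,o_{e,r-1}$ are independent standard Gaussians in those subspaces. So $(\xi_r^e)_e$ is conditionally standard Gaussian, as claimed.

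\emph{The entropy of the data.} By the chain rule and (E2), it is at most
\[
\E H\big(\mu_b\,|\,\mathcal N(0,\sigma^2)\big)+\tfrac12\|\sigma^{-1}\|^2\,\E\int_0^T\big|\big(Z(x(t))-Z_{\lfloor tT\rfloor}\big)x(t)\big|^2\dee t .
\]
By \eqref{eq:moments}, the integrand has expectation $\lesssim1/T$, so the second term is $\lesssim m$. For the first term, note that given $b$ the vector
\[
x(1)=\sigma\Big(W(1)+\int_0^1\sigma^{-1}\big(x(0)+B(x,x)-Ax\big)\dee t\Big)
\]
has law $\mu_b$. So (E1), (E2) and \eqref{eq:moments} show that this term is $\lesssim m$ too. The lemma now follows from (E1).
\end{proof}

\subsection{Delocalization and decorrelation}\label{sec:deloc}

Fix an integer $J\ge1$, and put $t_*=\lceil J/\gamma_*\rceil$ and $T=Jt_*$. In this subsection and the next we assume
\begin{equation}\label{eq:mlarge}
m\ge(\Theta T)^{C_1}
\end{equation}
for a sufficiently large absolute constant $C_1$. For a $d\times J$ matrix $\mathbf X$ with columns $\mathbf X_a$, define the norm
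\[
\|\mathbf X\|_*=\|\mathbf X\|+\Big(\sum_{a=1}^J\|\mathbf X_a\|_\infty^2\Big)^{1/2}\le2\|\mathbf X\|_F .
\]
Let $\mathbf x$ be the matrix with columns $x(at_*)$, $1\le a\le J$. The trivial bound on $\|\mathbf x\|_*$ grows like $\sqrt J$.

\begin{lemma}\label{lem:deloc}
We have $\E\|\mathbf x\|_*\lesssim1$. In particular, $\E\|x(0)\|_\infty\lesssim J^{-1/2}$.
\end{lemma}

\begin{proof}
Use Splitting I. Then \eqref{eq:frozen} is a linear equation whose coefficients $Z^e=d^{-1/2}L^e\xi^e$ depend only on $\xi$ and on the factors $L^e$. We first show that the factors can be replaced by one of a small number of deterministic choices.

\emph{Step 1: discretizing the factors.} Let $\mathcal Y$ be the set of arrays $(y_r)$ with $\max_r|y_r|\le T^2$. For such an array, $\sum_l\|P_l\|_F=\sum_r|y_r|^2\lesssim_T1$. Put
\[
\bar P_n=\sum_{n(l)=n}P_l,\qquad I=\{l:\|P_l\|_F>d^{-1/2}\}.
\]
The \emph{label} of the array consists of the set $I$ and of the entries of all $\bar P_n$ and all $P_l$ with $l\in I$, rounded down to multiples of $1/d$. Since $|I|\lesssim_T\sqrt d$, the logarithm of the number of labels is $\lesssim_T\sqrt d\log d$. By \eqref{eq:mlarge}, there are at most $e^m$ labels.

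For each label $\kappa$, fix one array with that label, and denote its matrices by $\hat P_l,\hat\Gamma^e,\hat L^e$. Define antisymmetric matrices $\hat Z_r$ by $\hat Z^e=d^{-1/2}\hat L^e\xi^e$. They depend only on $\kappa$ and $\xi$.

Suppose that the sampled array lies in $\mathcal Y$ and has label $\kappa$. Put $\delta_l=\|P_l-\hat P_l\|_F$. Then $\delta_l\lesssim_T1/d$ on $I$, $\delta_l\le2d^{-1/2}$ off $I$, and $\sum_l\delta_l\lesssim_T1$. Hence $\sum_l\delta_l^2\lesssim_Td^{-1/2}$. For $l\notin\{i,j\}$, the number $s_{ijl}$ depends only on the shells of $i,j,l$. So $\Gamma^e-T^{-1}\mathrm{Id}$ is a combination of the $\bar P_n$, $P_i$ and $P_j$ with coefficients of size $\lesssim1$, and
\[
\|\Gamma^e-\hat\Gamma^e\|_F\lesssim_Td^{-1}+\delta_i+\delta_j .
\]
The differential of the Cholesky factor is $\dee L=L\,\mathrm{Low}(L^{-1}\dee\Gamma\,L^{-\top})$, where $\mathrm{Low}$ keeps the strictly lower triangle and half of the diagonal. On the segment from $\Gamma^e$ to $\hat\Gamma^e$, the matrices and their inverses have norm $\lesssim_T1$. So $L^e-\hat L^e$ obeys the same bound as $\Gamma^e-\hat\Gamma^e$. Since $\hat Z^e-Z^e=(\hat L^e-L^e)(L^e)^{-1}Z^e$, we obtain
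\begin{equation}\label{eq:Zclose}
\sum_r\|Z_r-\hat Z_r\|_F^2\lesssim_T\sum_i(d^{-2}+\delta_i^2)\sum_{r,j}(Z_r)_{ij}^2\lesssim_Td^{-1/2}\sum_r\|Z_r\|^2 .
\end{equation}

\emph{Step 2: comparison with a linear equation.} Let $\mathbf X^\kappa_a$ be the value at time $at_*$ of the pathwise solution of
\[
\dee\hat x=(\hat Z_{\lfloor tT\rfloor}-A)\hat x\,\dee t+\sigma\,\dee\widetilde W,\qquad\hat x((a-1)t_*)=0 .
\]
The matrix $\mathbf X^\kappa$ is a function of $(\xi,\widetilde W)$. Since $\hat Z_r$ is antisymmetric, the propagator of this equation from time $t'$ to time $t$ has norm at most $e^{-\gamma_*(t-t')}$. If the sampled array has label $\kappa$, Duhamel's formula gives
\[
|x(at_*)-\mathbf X_a^\kappa|\le e^{-J}|x((a-1)t_*)|+\max_r\|Z_r-\hat Z_r\|\int_0^T|x(t)|\,\dee t .
\]
By \eqref{eq:moments}, \eqref{eq:Zclose} and \eqref{eq:mlarge}, the sum of these errors over $a$, taken on the event $(y_r)\in\mathcal Y$, has expectation $\lesssim1$. By Chebyshev's inequality, the complementary event has probability $\lesssim T^{-2}$. Its contribution to $\E\|\mathbf x\|_*$ is therefore $\lesssim\sqrt J/T\le1$. Thus
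\begin{equation}\label{eq:reduction}
\E\|\mathbf x\|_*\lesssim1+\E\max_\kappa\|\mathbf X^\kappa\|_* .
\end{equation}

\emph{Step 3: the entropy inequality.} Fix $\kappa$. Under $\PP_0$, given $\xi$, the columns of $\mathbf X^\kappa$ are independent centered Gaussian vectors. Their covariances are at most $\|\sigma\|^2(2\gamma_*)^{-1}\mathrm{Id}\le(\Theta/m)\mathrm{Id}$. Adding independent centered Gaussians can only increase the expectation of a norm. So by (G) and \eqref{eq:mlarge},
\[
\E_0\big[\|\mathbf X^\kappa\|_*\,\big|\,\xi\big]\le(\Theta/m)^{1/2}\big(\sqrt d+\sqrt J+C\sqrt{J\log d}\big)\lesssim1 .
\]
Moreover, given $\xi$, the norm $\|\mathbf X^\kappa\|_*$ is a $2(\Theta/m)^{1/2}$-Lipschitz function of a standard Gaussian vector. By (G), $\log\E_0\exp(m\|\mathbf X^\kappa\|_*)\lesssim m$. Summing over at most $e^m$ labels gives
\[
\log\E_0\exp\big(m\max_\kappa\|\mathbf X^\kappa\|_*\big)\lesssim m .
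\]
Now (E1) and Lemma~\ref{lem:entropy} give $\E\max_\kappa\|\mathbf X^\kappa\|_*\lesssim1$. With \eqref{eq:reduction}, this proves the first claim. The second follows from stationarity and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The antisymmetric part of the reaction}\label{sec:K}

The bound on $\|\mathbf x\|$ says that the vectors $x(at_*)$ point in many different directions. We use it to show that few of them can be exceptional for $K_n$.

\begin{lemma}\label{lem:K}
For $1\le n\le N$ we have $\E\,\Delta_n(x(0))^{1/2}\lesssim J^{-1/4}$.
\end{lemma}

\begin{proof}
Use Splitting II. The law of $\mathbf x$ does not depend on the splitting, so Lemma~\ref{lem:deloc} still applies. For $u\in\R^{T^2+1}$, let $\xi(u)$ be the antisymmetric matrix on $V_{n-1}$ with entries $\xi^e\cdot u$ above the diagonal. Define
\[
\Psi(\xi)=\sup_{\|U\|\le1}\Big(\sum_{a=1}^J\big(\|\xi(u_a)\|-3\sqrt{m_{n-1}}\,|u_a|\big)_+^2\Big)^{1/2},
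\]
where $U$ runs over matrices with columns $u_1,\dots,u_J$. For $\|U\|\le1$ we have $\sum_a\|\xi(u_a)\|_F^2\le2|\xi|^2$. So $\Psi$ is $\sqrt2$-Lipschitz.

For a fixed unit vector $u$, (G) gives $\E_0\|\xi(u)\|\le\sqrt{8m_{n-1}}$, with subgaussian fluctuations of order one. The supremum over unit vectors is at most $\frac{100}{99}$ times the maximum over a $\frac1{100}$-net, which we may take to have at most $e^{CT^2}$ points. Since $\frac{100}{99}\sqrt8<3$, it follows that $\E_0\Psi\le C\sqrt J\,T\le\sqrt m$. By (G), $\log\E_0e^{\sqrt m\,\Psi}\le2m$. Hence (E1) and Lemma~\ref{lem:entropy} give
\begin{equation}\label{eq:Psi}
\E\Psi\lesssim\sqrt m .
\end{equation}

All pairs $e$ in shell $n-1$ have the same factor $L^e=L$. Let $u_a$ be the row of $L$ with index $r_a=at_*T$, and let $U$ have the columns $u_a$. By \eqref{eq:xi},
\[
\|U\|^2\le1+s^2\|\mathbf x\|^2,\qquad|u_a|\le T^{-1/2}+s|x_n(at_*)| ,
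\]
and
\[
k_n\|K_n(x_n(at_*))\|\le d^{-1/2}\|\xi(u_a)\|+(Td)^{-1/2}\|G_{r_a}\| .
\]
Also $3s(m_{n-1}/d)^{1/2}=3\sqrt{3/2}\,k_nM^{-1/2}\le4k_nM^{-1/2}$. By homogeneity in $U$, we conclude that
\[
\Big(\sum_a\Delta_n(x(at_*))^2\Big)^{1/2}\le d^{-1/2}\Psi\,\|U\|+\Big(\frac1T\sum_a\big(3+d^{-1/2}\|G_{r_a}\|\big)^2\Big)^{1/2}.
\]
The square root of the right side has expectation $\lesssim1$, by the Cauchy--Schwarz inequality, \eqref{eq:Psi}, Lemma~\ref{lem:deloc} and $J\le T$. By stationarity and Jensen's inequality,
\[
\E\,\Delta_n(x(0))^{1/2}\le\E\Big(\frac1J\sum_a\Delta_n(x(at_*))^2\Big)^{1/4}\lesssim J^{-1/4}.\qedhere
\]
\end{proof}

\subsection{Concluding the proof of Proposition~\ref{prop:typical}}

Lemmas~\ref{lem:deloc} and~\ref{lem:K} give $\E\Delta^{1/2}\lesssim J^{-1/4}$, where $\Delta=\Delta(x(0))$. By \eqref{eq:moments},
\[
\E\av{\Delta^3}\le\big(\E\Delta^{1/2}\big)^{1/2}\big(\E\Delta^{11/2}\big)^{1/2}\lesssim J^{-1/8}.
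\]
Choose $J=\lceil m^{1/(4C_1)}\rceil$. Since $T\le2\Theta J^2$, condition \eqref{eq:mlarge} holds when $m\ge\Theta^p$ and $p$ is large. By Markov's inequality, (3) fails with probability at most $\Theta^Cm^{-1/(32C_1)}$. Adding \eqref{eq:12} and increasing $p$ makes the total at most $m^{-1/p}$. This proves Proposition~\ref{prop:typical}, and with it Theorem~\ref{thm:main}. \qed

\section{The energy spectrum}\label{sec:spectrum}

We now prove Theorem~\ref{thm:spectrum} for every local $b$ that satisfies (1)--(3), increasing $\lambda_0$ if necessary. The upper bound follows from Theorem~\ref{thm:main}(iii) with $\Lambda=\lambda^2$. For the lower bound, put $Y_j=\av{|v_j|^2}$. The next lemma says that these numbers cannot drop quickly.

\begin{lemma}\label{lem:second}
We have $Y_0+Y_1\ge c\beta^{-2/3}$. There is an absolute constant $C_2\ge1$ such that, for $1\le n\le N$,
\begin{equation}\label{eq:second}
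Y_{n-1}\le C_2\Big(Y_n+Y_{n+1}+\sum_{i\ge1}\beta^{-i/2}Y_{n-1-i}+\beta^{-2(n+1)/3}+(\nu\beta^{2n-1})^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:stationarity} to $\varphi=(\alpha^2+|x_0|^2)^{1/2}$ with $\alpha>0$. Since $\epsilon_0\ge\frac12$ and $m\ge2$, we have $\frac12\operatorname{tr}\sigma^2\nabla^2\varphi\ge1/(4\varphi)$. Put $Y=Y_0+Y_1$. Using \eqref{eq:F} and Jensen's inequality, and letting $\alpha\to0$, we get $\frac14Y^{-1/2}\le C\beta Y+Y^{1/2}$. This proves the first claim.

For the second claim, let $u,y,z,f$ be as in Section~\ref{sec:bounds}. Let $U$ be the vector formed by $y$ and by $\beta^{-i/4}v_{n-1-i}$ for $i\ge0$. Put
\[
\alpha=\beta^{-(n+1)/3},\qquad w=\alpha^2+|U|^2,\qquad\Phi=\frac{f\cdot y}{w}.
\]
As a function of $U$, this satisfies $|\nabla\Phi|\le C$ and $\|\nabla^2\Phi\|\le C/\alpha$. We estimate the terms of \eqref{eq:stationarity} after dividing by $\beta^{n+1}$.

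For $j<n$ we have $|F_j|\le C\beta^{(n-j)/2}w$. So these shells contribute at most
\[
C\sum_{j<n}\beta^{j-n}|F_j|\le C\beta^{-1/2}w\le0.1w
\]
in absolute value. For shell $n$ we have $F_n=f+O(|u||y|+|y|^2+|z|^2)$, and
\[
\nabla_y\Phi\cdot f=\frac{|f|^2}w-\frac{2(f\cdot y)^2}{w^2}\ge2|f|-w-C|y|^2 .
\]
By \eqref{eq:Qdiag} and Young's inequality, it follows that
\[
\nabla_y\Phi\cdot F_n\ge1.8|u|^2-w-C\big(|y|^2+|z|^2+\|u\|_\infty^2\big).
\]
Since $\gamma_n=\nu\beta^{3n}$, the damping term is at most $C\nu\beta^{2n-1}\sqrt w\le0.1w+C(\nu\beta^{2n-1})^2$. The noise term is at most $C\alpha^{-1}\beta^{-n-1}\sum_j\beta^j\epsilon_j\le C\alpha^2$. Finally, (3) gives $\av{\|u\|_\infty^2}\le k_N^{-4/3}\le\alpha^2$. Altogether,
\[
1.8Y_{n-1}\le1.2\av w+C\big(Y_n+Y_{n+1}+\alpha^2+(\nu\beta^{2n-1})^2\big).
\]
Since $\av w=\alpha^2+Y_n+Y_{n-1}+\sum_{i\ge1}\beta^{-i/2}Y_{n-1-i}$, this is \eqref{eq:second}.
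\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
Put $\theta=1/(4C_2)$ and $\delta=\log(1/\theta)/\log\lambda$, so that $\theta^n=k_n^{-\delta}$. Let $\nu k_n^{4/3+\delta}\le1$. This means $\nu\beta^{2n}\le\theta^n$, and it forces $n<N$. By Lemma~\ref{lem:second},
\[
\bar Y:=\max_{0\le j\le n+1}\theta^{-j}Y_j\ge c\beta^{-2/3}.
\]
Suppose that the maximum is attained at some $j\le n-1$. For large $\lambda$ we have $\beta^{-2(j+2)/3}\le\beta^{-4/3}\theta^j$, and also $(\nu\beta^{2j+1})^2\le\beta^{-2}\theta^j$. Apply \eqref{eq:second} with $j+1$ in place of $n$, and divide by $\theta^j$. For large $\lambda$,
\[
\bar Y\le C_2\Big(2\theta+\sum_{i\ge1}(\theta\sqrt\beta)^{-i}\Big)\bar Y+2C_2\beta^{-4/3}\le\tfrac34\bar Y+2C_2\beta^{-4/3}.
\]
This contradicts $\bar Y\ge c\beta^{-2/3}$ once $\lambda$ exceeds an absolute constant. So the maximum is attained at $n$ or $n+1$, and
\[
\av{|x_n|^2+|x_{n+1}|^2}\ge\beta^{-n-1}(Y_n+Y_{n+1})\ge c\,\beta^{-n-5/3}\theta^{n+1}=c_\lambda k_n^{-2/3-\delta}.\qedhere
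\]
\end{proof}

\end{document}
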